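# FANO SCHEMES OF SMOOTH HYPERSURFACES

Claude

*Autonomous unpublished manuscript*

Let $X\subset\mathbf P^n$ be a hypersurface of degree $d\ge3$ over an algebraically closed field $k$, and let $F_r(X)$ be the scheme of $r$-planes in $X$. Its expected dimension is $\delta=(r+1)(n-r)-\binom{d+r}r$. Debarre and Manivel proved that for $X$ *general*, $F_r(X)$ has dimension $\delta$ when $\delta\ge0$ and is irreducible when $\delta>0$ ([DM], th. 2.1, which also covers complete intersections; in characteristic zero see also [B]). We ask when "general" can be replaced by "smooth".

Put $b=\binom{d+r-1}r$, and suppose that $k$ has characteristic zero. Harris, Mazur and Pandharipande obtained the expected dimension for all smooth $X$ when $n$ is extremely large [HMP]. Starr found one component of dimension $\delta$ for $n\ge b+r$ [St]. Beheshti and Riedl proved that $F_r(X)$ has dimension $\delta$ for $n\ge2b+r-2$ and is irreducible for $n\ge2b+r$ [BR]. For lines, the optimal condition for the dimension is $n\ge b=d$. This is the de Jong–Debarre conjecture, recently proved by Yu [Y].

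Our main result (th. 4.1) gives the exact answer to both questions, in every degree, as soon as $r\ge22d$: *in characteristic zero, and assuming $\delta\ge0$, the scheme $F_r(X)$ has dimension $\delta$ for every smooth $X$ if and only if $n\ge b$, and it is irreducible of dimension $\delta$ for every smooth $X$ if and only if $n\ge b+1$.* We do not determine the optimal bounds for $r<22d$.

Notation is fixed in §1. In §2 we count points over finite fields, and bound each exponential sum by the critical locus of its phase. A crude estimate already gives a result for all $r$, valid in characteristic zero or $>d$: *the Fano scheme of any smooth complete intersection of $s$ hypersurfaces of degrees between $2$ and $d$ is irreducible of the expected dimension when $n\ge2sb+s-1$.*

The factor $2$ is removed in §3, by a theorem on forms which does not involve $X$. It bounds the dimension of a family of forms stable under the linear group in terms of the longest sum of powers $x_1^d+\dots+x_\tau^d$ that it contains. There are two exceptional cases. In §4 we show that they account for the degenerate parametrizations of $r$-planes, and we deduce the main theorem.

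## 1. Notation

Let $V$ be a vector space of dimension $N=n+1$, and let $W$ be a vector space with basis $x_1,\dots,x_\ell$. The characteristic of $k$ is always zero or $>d$. Set $h_e(m)=\dim\operatorname{Sym}^ek^m$ for $m\ge1$, and $h_e(m)=0$ for $m\le0$. Then $h_{e+1}(m)=\sum_{m'\le m}h_e(m')$. We abbreviate
$$a_m=h_d(m),\qquad b_m=h_{d-1}(m),\qquad c_m=h_{d-2}(m),$$
so that $b=b_{r+1}$.

Elements of $\operatorname{Sym}^eW$ are viewed as forms on $W^*$. A subset of $k^s\otimes\operatorname{Sym}^eW$ is *stable* if it is closed and invariant under $GL(W)$. It is then preserved by all linear substitutions, and its irreducible components are stable. For a nonempty stable $\Sigma\subset\operatorname{Sym}^dW$, we write $\tau(\Sigma)$ for the largest $t$ such that $x_1^d+\dots+x_t^d\in\Sigma$. It vanishes only for $\Sigma=\{0\}$.

For a form $P$ of degree $\ge2$ on a vector space, $\kappa(P)$ is the codimension of the cone $\{dP=0\}$. The conditions $\kappa\le i$ are closed. The integer $\kappa$ does not increase under linear substitutions, and it is additive for forms in disjoint sets of variables.

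For $f\in\operatorname{Sym}^eV^*$ and $\lambda\in\operatorname{Sym}^eW$, define a form on $\operatorname{Hom}(W,V)$ by
$$f_\lambda(\varphi)=\langle f,\varphi(\lambda)\rangle,\qquad\text{where }\langle f,v^e\rangle=f(v).$$
Then $f\circ\varphi=0$ if and only if $f_\lambda(\varphi)=0$ for all $\lambda$. By additivity,
$$\kappa(f_\lambda)=t\,\kappa(f)\qquad\text{for }\lambda=x_1^e+\dots+x_t^e.\tag{1.1}$$

**(1.2)** Let $X$ be a smooth complete intersection of degrees $d_1,\dots,d_s\le d$, and put $\delta=(r+1)(n-r)-\sum\binom{d_i+r}r$. Every component of $F_r(X)$ has dimension $\ge\delta$. Moreover $F_r(X)$ is nonempty if $\delta\ge0$ and $n\ge2r+s$ ([DM], th. 2.1.b). For a hypersurface of degree $\ge3$, the first inequality implies the second.

The equations of $X$ have coefficients in a finitely generated ring. Reducing modulo a suitable maximal ideal, we obtain a smooth $X$ over a finite field of characteristic $>d$. We can keep unchanged the dimension and the number of geometric components of $F_r(X)$, and also the dimensions of finitely many constructible sets attached to the equations ([EGA], §9).

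We then let $\mathbf F_q$ run through the extensions of this finite field, with a nontrivial additive character $\psi$. A constructible set of dimension $m$ has $O(q^m)$ points. By [LW], $F_r(X)$ has dimension $\delta$ if it has $O(q^\delta)$ points, and it is moreover irreducible if it has at most $(1+o(1))q^\delta$ points.

## 2. Exponential sums and complete intersections

Point counting was used by Browning and Vishe to study rational curves on smooth hypersurfaces [BV]. Mishra used it to prove the following theorem for $s=1$, $r\ge2$ and $n\ge2^d(d-1)\binom{d+r-1}{r-1}$; his paper [M] also announces related work of Hase-Liu. Replacing Weyl differencing by the estimates of Deligne and Katz is an idea of Pugin, developed by Sawin for Fermat hypersurfaces [Sa].

**Theorem 2.1.** *Let $X\subset\mathbf P^n$ be a smooth complete intersection of degrees $d_1,\dots,d_s$, with $2\le d_i\le d$, in characteristic zero or $>d$. If $r\ge1$ and $n\ge2s\binom{d+r-1}r+s-1$, then $F_r(X)$ is irreducible of dimension $\delta$.*

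Both lemmas below will be used again in §4.

**Lemma 2.2** ([De], [K])**.** *Let $P$ be a polynomial of degree $\le e$ in $M$ variables over $\mathbf F_q$, where $2\le e<\operatorname{char}\mathbf F_q$, and let $P_e$ be its part of degree $e$. The average of $\psi(P)$ over $\mathbf F_q^M$ is $O(q^{-\kappa(P_e)/2})$, with a constant depending only on $M$ and $e$.*

We may assume that $q$ is large and that $\kappa=\kappa(P_e)$ is positive. By Bertini's theorem, there is a rational subspace of dimension $\kappa$ on which $P_e$ is nonsingular. On each of its cosets, the sum of $\psi(P)$ has modulus at most $(e-1)^\kappa q^{\kappa/2}$ ([De], th. 8.4). ∎

The second lemma is an elementary analogue of Green's restriction theorem [G].

**Lemma 2.3.** *Let $\Sigma\subset k^s\otimes\operatorname{Sym}^eW$ be stable, and let $0\le t<\ell$. Consider the elements $\sum_{i=1}^{t+1}\varepsilon_i\otimes x_i^e$, where the $\varepsilon_i\in k^s$ are nonzero.*

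a) *If one of them is not in $\Sigma$, then $\operatorname{codim}\Sigma\ge h_e(\ell-t)$.*

b) *If none of them is in $\Sigma$, then $\operatorname{codim}\Sigma\ge s\,h_e(\ell-t)$.*

We may assume $\Sigma$ irreducible. Let $t'\le t$ be maximal such that $\lambda_0=\sum_{i\le t'}\varepsilon_i\otimes x_i^e$ lies in $\Sigma$, for the given $\varepsilon_i$ in case a) and for some $\varepsilon_i$ in case b). Let $A$ be $\varepsilon_{t'+1}\otimes k[x_{t'+1},\dots,x_\ell]_e$ in case a), and $k^s\otimes k[x_{t'+1},\dots,x_\ell]_e$ in case b).

Suppose that $\lambda_0+\lambda'\in\Sigma$ with $0\ne\lambda'\in A$. Substituting suitable multiples of $x_{t'+1}$ for $x_{t'+1},\dots,x_\ell$ contradicts the maximality of $t'$. So $\Sigma$ meets $\lambda_0+A$ in exactly one point, and $\operatorname{codim}\Sigma\ge\dim A$. ∎

For $t\ge\ell$, both inequalities hold trivially.

*Proof of theorem 2.1.* Take $\ell=r+1$. Since $b\ge\ell$ and $\binom{d_i+r}r\le\ell b$, the scheme $F_r(X)$ is nonempty. We work over a finite field as in (1.2).

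Let $f_1,\dots,f_s$ be the equations, and let $f$ be a nontrivial combination of those of a given degree. Complete $f$ to a system of $s$ equations for $X$. By smoothness, $\{df=0\}$ meets the zero set of the other $s-1$ only at the origin. Hence $\kappa(f)\ge\nu:=N-s+1$, and $\nu>2sb$ by hypothesis.

By orthogonality of characters,
$$q^{\sum h_{d_i}(\ell)-\ell N}\,\#\{\varphi\mid f_i\circ\varphi=0\text{ for all }i\}=\sum_{\lambda_1,\dots,\lambda_s}\operatorname*{avg}_\varphi\ \psi\Big(\sum_i(f_i)_{\lambda_i}(\varphi)\Big).$$
The zero term equals $1$. For any other term, let $e$ be the largest $d_i$ with $\lambda_i\ne0$, and let $P_e$ be the part of degree $e$ of the phase. Let $s_e$ be the number of equations of degree $e$.

By additivity of $\kappa$ and lemma 2.3.b, the tuples $(\lambda_i)_{d_i=e}$ with $\kappa(P_e)<(t+1)\nu$ form a cone of dimension at most
$$s_e\big(h_e(\ell)-h_e(\ell-t)\big)\le s_etb.$$
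For $t=0$ this cone is $\{0\}$. Each $\lambda_i$ of degree $<e$ varies in a space of dimension $\le b$. By lemma 2.2, the terms with $t\nu\le\kappa(P_e)<(t+1)\nu$, where $t\ge1$, therefore contribute $O(q^{t(sb-\nu/2)})=O(q^{-1/2})$.

The sum is thus $1+O(q^{-1/2})$. Each rational $r$-plane in $X$ gives $\#GL_\ell(\mathbf F_q)$ maps $\varphi$, and we conclude by (1.2). ∎

## 3. Stable families of forms

In this section $k$ has characteristic zero and $d\ge3$. Lemma 2.3 gives $\dim\Sigma\le\tau(\Sigma)\,b_\ell$ for stable $\Sigma\subset\operatorname{Sym}^dW$, and we need half of this bound. It is known that the members of $\Sigma$ have strength bounded in terms of $d$ and an equation of $\Sigma$ [BDE]. Here we need an estimate that depends only on $\tau(\Sigma)$ and remains accurate when $\tau(\Sigma)$ is proportional to $\ell$.

For a subspace $L\subset W$, put $I_L=L\cdot\operatorname{Sym}^{d-1}W$. Let $\mathcal S_u$ be the union of the $I_L$ with $\dim L=u$.

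**Theorem 3.1.** *Assume $\ell\ge22d-2$. Let $\Sigma\subset\operatorname{Sym}^dW$ be stable and irreducible, and put $\tau=\tau(\Sigma)$. Then*
$$\dim\Sigma\le\tfrac12\tau(b_\ell+1),$$
*unless $\Sigma\subset\mathcal S_u$ and $\tau\ge2u$ for some $u\in\{1,2\}$. If $\tau=1$, then $\dim\Sigma\le3c_\ell$.*

We attach to $\Sigma$ a nonincreasing sequence of integers $u_m$. If it falls steadily to zero, $\Sigma$ is small. If it pauses at a value $u>0$, we can remove $u$ variables and lower $\tau$ by $2u$. In the next three lemmas, $\ell$ is arbitrary.

Put $R^m=k[x_1,\dots,x_m]$ and $\Sigma_m=\Sigma\cap R^m$. This is also the image of $\Sigma$ under $x_{m+1}=\dots=x_\ell=0$, so it is irreducible. For $\tau<m\le\ell$, it is a proper subvariety of $R^m_d$. At a smooth point $\mu$ of $\Sigma_m$, define
$$\mathfrak a_j(\mu)=\{g\in R^m_j\mid gR^m_{d-j}\subset T_\mu\Sigma_m\}\qquad(0\le j\le d).$$
This is a proper subspace of $R^m_j$; in particular $\mathfrak a_0(\mu)=0$. Let $u_m$ be the dimension of $\mathfrak a_1(\mu)$ for general $\mu$. For $0\le m\le\tau$, we set $u_m=\min(m+1,\tau)$.

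**Lemma 3.2.** *Let $\tau<m<\ell$. Suppose that $\mu\in\Sigma_{m+1}$ and its restriction $\mu_0\in\Sigma_m$ are smooth points. Then restriction embeds $\mathfrak a_1(\mu)$ in $\mathfrak a_1(\mu_0)$. We have $\tau\ge u_{\tau+1}\ge u_{\tau+2}\ge\cdots$, and*
$$\dim\Sigma\le\sum_{m=0}^{\ell-1}u_m\,c_{\ell-m}.$$

Write $z=x_{m+1}$. Let $g=z^ig_i+z^{i+1}g_{i+1}+\cdots$ be in $\mathfrak a_j(\mu)$, with coefficients in $R^m$. We claim that $g_i\in\mathfrak a_{j-i}(\mu_0)$.

Take $h\in R^m_{d-j}$ and $y\in R^m_1$. The substitution $z=\epsilon y$ maps $\Sigma_{m+1}$ to $\Sigma_m$. It sends the tangent vector $hg$ to the tangent vector $\epsilon^iy^ihg_i+O(\epsilon^{i+1})$ at the image of $\mu$. Dividing by $\epsilon^i$ and setting $\epsilon=0$ gives $y^ihg_i\in T_{\mu_0}\Sigma_m$. The products $y^ih$ span $R^m_{d-j+i}$, so the claim holds.

The case $j=1$ gives the embedding and the monotonicity. Also $u_{\tau+1}\le\tau$, because $\mathfrak a_1$ is a proper subspace.

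Let $\alpha_m(j)$ be the generic dimension of $\mathfrak a_j$ on $\Sigma_m$. Filtering by powers of $z$, we get $\alpha_{m+1}(j)\le u_m+\sum_{i=2}^j\alpha_m(i)$. It follows by induction on $m>\tau$ that
$$\alpha_m(j)\le\sum_{i=0}^{m-1}u_i\,h_{j-2}(m-i)\qquad(2\le j\le d).$$
The induction starts because the right side equals $h_j(\tau+1)-1$ for $m=\tau+1$. Now take $m=\ell$ and $j=d$. If $\tau=\ell$, the asserted bound equals $a_\ell$ and there is nothing to prove. ∎

Let $\Sigma'$ be a stable set of forms in $\ell-u$ variables. We say that $\Sigma$ *lies over* $\Sigma'$ if every $\lambda\in\Sigma$ restricts to a member of $\Sigma'$ on some subspace of codimension $u$ of $W^*$. The Grassmannian is complete, so it is enough to check this for general $\lambda$.

**Lemma 3.3.** *Suppose that $u_m=u_{m+1}=u>0$ for some $m$ with $\tau<m<\ell$. Then $\Sigma$ lies over an irreducible stable set $\Sigma'$ of forms in $\ell-u$ variables with $\tau(\Sigma')\le\tau-2u$.*

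Let $\mu$ be a form on a space $U$ of dimension $i\in\{m,m+1\}$. Call $\mu$ *regular* if it is a smooth point of $\Sigma_i$ with $\dim\mathfrak a_1(\mu)=u$. Let $U_\mu\subset U$ then be the zero set of $\mathfrak a_1(\mu)$. If $\dim U=m+1$, and if $\mu$ and its restriction to a hyperplane $H$ are regular, lemma 3.2 gives
$$H_\mu=U_\mu\cap H,\tag{3.4}$$
where the left side depends only on $\mu|_H$. Note that $\dim H_\mu=m-u\ge1$.

*First step: if $\mu\in\Sigma_{m+1}$ is general, every form on $U$ which agrees with $\mu$ on $U_\mu$ lies in $\Sigma_{m+1}$.*

Consider the invariant dense open subset of $\Sigma_{m+1}$ where $\mu$ and its general hyperplane restriction are regular. On it, $\gamma:\mu\mapsto U_\mu$ is an equivariant, hence smooth, morphism to a Grassmannian. By (3.4), if a tangent vector $\dot\mu$ vanishes on a general hyperplane $H$, then $d\gamma(\dot\mu)\in\operatorname{Hom}(U_\mu,U/U_\mu)$ vanishes on $U_\mu\cap H$.

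Apply this to $\dot\mu=xz_1\cdots z_{d-1}$, where $x\in\mathfrak a_1(\mu)$ and the $z_i$ are general linear forms. Since $d\ge3$, the map $d\gamma(\dot\mu)$ vanishes on two distinct hyperplanes of $U_\mu$, so it is zero. These products span the space $I$ of forms of degree $d$ vanishing on $U_\mu$. Thus the fibre of $\gamma$ through $\mu$ is everywhere tangent to the fixed vector space $I$. In characteristic zero, its closure is therefore invariant under translation by $I$.

*Second step: for general $\lambda\in\Sigma$, there is a subspace $\Omega\subset W^*$ of codimension $u$ such that $U_\lambda=U\cap\Omega$ for general $U\subset W^*$ of dimension $m+1$.*

For $i=m,m+1$, consider the variety of pairs $(e,U)$ with $\dim U=i$ and $e\in\mathbf PU$. Let $Z_i$ be the closure of the set where $\lambda|_U$ is regular and $e\in\mathbf PU_\lambda$. It is irreducible of codimension $u$, and it dominates the Grassmannian.

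Pull back $Z_m$ and $Z_{m+1}$ to the variety of flags $e\in\mathbf PH\subset\mathbf PU$. Both preimages are irreducible of codimension $u$. By (3.4) the first is contained in the second, so they are equal.

Any two $m$-dimensional subspaces containing $e$ are joined by a chain of such subspaces, in which consecutive members lie in a common space of dimension $m+1$. Membership in $Z_m$ or $Z_{m+1}$ therefore depends only on $e$. So both are preimages of an irreducible variety $Z\subset\mathbf PW^*$ of codimension $u$. Its general linear section $Z\cap\mathbf PU=\mathbf PU_\lambda$ is a linear space. Hence $Z$ has degree one, and $Z=\mathbf P\Omega$.

*Third step.* Let $\Sigma'$ be the set of forms $\nu$ on $k^{\ell-u}$ with the following property: for every linear map $A:k^{m+1-u}\to k^{\ell-u}$, all extensions of $\nu\circ A$ to $k^{m+1}$ lie in $\Sigma_{m+1}$. This set is stable. By the first two steps, $\lambda|_\Omega$ has the property for general $A$, hence for all $A$. So $\Sigma$ lies over $\Sigma'$, and over one of its components.

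Put $v=\min(\tau(\Sigma'),m+1-u)$ and $u'=\min(u,m+1-u-v)$. Use coordinates $x_1,\dots,x_u,y_1,\dots,y_{m+1-u}$ on $k^{m+1}$. The form
$$\sum_{i\le v}y_i^d+\sum_{i\le u'}\big((y_{v+i}+x_i)^d-y_{v+i}^d\big)+\sum_{u'<i\le u}x_i^d$$
restricts to $\sum_{i\le v}y_i^d$ on $\{x=0\}$, so it lies in $\Sigma_{m+1}$. It is a sum of $\min(v+2u,m+1)$ powers of independent linear forms. Since $\tau<m+1$, we get $v+2u\le\tau$, and then $v=\tau(\Sigma')$. ∎

For cubics we need the sequence to drop a little faster.

**Lemma 3.5.** *If $d=3$ and $20\le\tau\le\ell-5$, then $u_{\tau+5}\le\tau-10$.*

Put $m=\tau+5$ and $U=k^m$, and suppose that $u_m\ge\tau-9$. Let $G\in\operatorname{Sym}^3U$ be a general point of the dual cone $\Sigma_m^\vee$. Let $U_G$ be the smallest subspace with $G\in\operatorname{Sym}^3U_G$. As $G$ is conormal to $\Sigma_m$ at a general point $\mu$, it is killed by $\mathfrak a_1(\mu)$. Hence $\rho:=\dim U_G\le m-u_m\le14$.

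Choose coordinates $x_1,\dots,x_{m-\rho},y_1,\dots,y_\rho$ with $U_G=\{x=0\}$. Let $Q\subset k[y]_2$ be the space of quadrics killing $G$. It has codimension at most $14$.

Every member of $\Sigma_m^\vee$ involves at most $\rho$ variables, so $T_G\Sigma_m^\vee\subset\operatorname{Sym}^3U_G+\mathfrak{gl}(U)G$. The cubics in $(x)Q+(x)^2$ are orthogonal to this space. By biduality ([GKZ], ch. 1, th. 1.1), they all lie in $\Sigma_m$.

This property of $Q$ is closed and invariant under $GL_\rho$. We may therefore replace $Q$ by a Borel-fixed subspace of the same dimension. Then $y_i^2\in Q$ for $i\le\rho-4$, since otherwise $Q$ would miss all $15$ quadratic monomials in the last five variables. As $\rho-4\le m-\rho$, the set $\Sigma_m$ contains
$$\sum_{i\le\rho-4}\big((y_i+x_i)^3-y_i^3\big)+\sum_{i>\rho-4}x_i^3.$$
This is a sum of at least $m-4=\tau+1$ independent cubes, a contradiction. ∎

**Lemma 3.6.** *Let $\ell\ge22d-2$. Let $\Sigma\ne\{0\}$ be an irreducible stable set of forms in at most $\ell$ variables, to which lemma 3.3 does not apply. Then $\dim\Sigma\le\frac12\tau b_\ell-\ell$.*

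From $m=\tau+1$ on, the $u_m$ decrease strictly until they vanish. Hence
$$u_m\le\min(m+1,\ \tau,\ 2\tau+1-m)_+,\tag{3.7}$$
where the subscript denotes the positive part. Lemma 3.2 then gives $\dim\Sigma\le B_d(\ell)$, with
$$B_d(m)=\sum_{i=0}^{\tau-1}\sum_{j=0}^{\tau+1}h_{d-2}(m-i-j).$$

*Suppose $d\ge4$.* For $m\ge1$ and $y=m+\frac52$, we claim that
$$B_4(m)\le\frac{7\tau}{15}\cdot\frac{y^3}6=\frac{7\tau}{15}\Big(h_3+\frac32h_2+\frac{49}{24}h_1+\frac{125}{48}h_0\Big)(m).$$
If $\tau\ge15m/28$, this follows from $B_4(m)\le h_4(m)\le my^3/24$.

Otherwise $x=(\tau+2)/y$ is at most $4/5$. In the double sum, $i+j$ has mean $\tau$ and variance $(\tau+1)^2/6$. Since $h_2(t)\le\frac12(t+\frac12)^2$ for every integer $t$, we get
$$B_4(m)\le\frac{\tau(\tau+2)}2\Big(\big(m+\tfrac12-\tau\big)^2+\frac{(\tau+2)^2}6\Big)=\tau\,\frac{y^3}6\Big(3x-6x^2+\frac72x^3\Big).$$
On $[0,4/5]$, the last factor is largest at $x=(4-\sqrt2)/7$, where it is less than $0.466<7/15$. This proves the claim.

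Take partial sums in $m$ of this inequality $d-4$ times. For $1\le e\le d-1$, we have $h_{e-1}(\ell)/h_e(\ell)=e/(\ell+e-1)<1/23$. Therefore
$$B_d(\ell)\le\frac{7\tau}{15}\Big(1+\frac3{2\cdot23}+\frac{49}{24\cdot23^2}+\frac{125}{48\cdot23^3}\Big)b_\ell<\tau\Big(\frac12-\frac1{1100}\Big)b_\ell.$$
This suffices, because $\ell\ge86$ and $b_\ell\ge h_3(\ell)\ge1276\,\ell$.

*Suppose $d=3$*, so that $\ell\ge64$ and $c_m=m_+$. If $\tau\le19$, then
$$B_3(\ell)=\tau(\tau+2)(\ell-\tau)\le21\,\tau(\ell-19)\le\tau\big(\tfrac14\ell(\ell+1)-\ell\big).$$

Let $\tau\ge20$. Lemma 3.5 gives $u_m\le\min(m+1,2\tau-5-m)_+$ for $m\ge\tau+5$. The same bound holds for $m\le\tau-3$. By (3.7), it is exceeded by at most $2,4,5,6,6,6,6$ for $m=\tau-2,\dots,\tau+4$. With $v=\tau-2$, lemma 3.2 gives
$$\dim\Sigma\le\sum_{0\le i,j<v}c_{\ell-i-j}+35(\ell-\tau+2).$$

Put $y=\ell+1$. The double sum is at most $vy^2/4$. Indeed, it equals $v^2(y-v)$ if $2v\le y$. If $2v>y$ and $t=y-v$, it equals
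$$a_\ell-2a_{\ell-v}\le\frac{y^3-2t^3}6=\frac{vy^2}4-\frac{(y-2t)^2(y+t)}{12}.$$
It remains to check that $\frac14\tau y+35(y+1-\tau)+y-1\le\frac12y^2$. The left side is affine in $\tau$. It equals $41y-666$ at $\tau=20$ and $\frac14y^2+y+34$ at $\tau=y$. Both values are at most $\frac12y^2$ for $y\ge65$. ∎

*Proof of theorem 3.1.* Choose $u\ge0$ maximal such that $\Sigma$ lies over an irreducible stable $\Sigma'$ in $\ell-u$ variables with $\tau(\Sigma')\le\tau-2u$. Lemma 3.3 does not apply to $\Sigma'$. Counting parameters, we find
$$\dim\Sigma\le\sigma_u+\dim\Sigma',\qquad\sigma_u:=u(\ell-u)+a_\ell-a_{\ell-u}.$$
Moreover
$$\sigma_u-u(b_\ell+1)=\sum_{i=0}^{u-1}\big(\ell-2i-2-(b_\ell-b_{\ell-i})\big).$$
The terms of this sum decrease. Since $c_m\ge m$, the first three are at most $\ell-2$, $-4$ and $-\ell-5$. So the sum is always at most $\ell-2$, it is at most $0$ for $u\notin\{1,2\}$, and
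$$\sigma_u\le u(b_\ell+1)+\ell+2-4u\qquad\text{for }u=1,2.\tag{3.8}$$

If $\Sigma'\ne\{0\}$, lemma 3.6 applied to $\Sigma'$ gives the desired bound. If $\Sigma'=\{0\}$, then $\Sigma\subset\mathcal S_u$ and $\tau\ge2u$, and the bound holds unless $u\in\{1,2\}$.

Finally, if $\tau=1$, lemma 3.3 cannot apply to $\Sigma$. Then (3.7) and lemma 3.2 give $\dim\Sigma\le3c_\ell$. ∎

## 4. Dimension and irreducibility

We come to the main result. The examples in part c) are the classical cones on the Fermat hypersurface, used for lines in [BR] and [Y].

**Theorem 4.1.** *Assume that $k$ has characteristic zero, $d\ge3$ and $r\ge22d$. Put $b=\binom{d+r-1}r$.*

a) *If $n\ge b$, then $F_r(X)$ is nonempty of pure dimension $\delta$ for every smooth hypersurface $X\subset\mathbf P^n$ of degree $d$.*

b) *If $n\ge b+1$, it is moreover irreducible.*

c) *Let $X$ be the Fermat hypersurface, and suppose $\delta\ge0$. If $n<b$, then $\dim F_r(X)>\delta$. If $n=b$, then $F_r(X)$ is reducible.*

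Assume $n\ge b$, and let $f$ be an equation of $X$. Since $\binom{d+r}r\le\frac12(r+1)b$, we have $\delta\ge r+1$, so $F_r(X)$ is nonempty. We let $\ell=\dim W$ take the four values $r-2,\dots,r+1$. Theorem 3.1 applies to each of them.

Let $L\subset W$ have dimension $u\in\{1,2\}$, with basis $x_1,\dots,x_u$ and complement $Y$. Write $\lambda\in I_L$ as $\sum x_ig_i$ modulo $(L)^2$, with $g_i\in\operatorname{Sym}^{d-1}Y$. For $\pi=(p_1,\dots,p_u)\in\operatorname{Hom}(L,V)$, put
$$\kappa(\pi,\lambda)=\kappa\Big(\sum_i(\partial_{p_i}f)_{g_i}\Big).$$
When $\varphi|_L=\pi$ is fixed, $f_\lambda(\varphi)$ is a polynomial of degree $\le d-1$ in $\varphi|_Y$. The form in parentheses is $d$ times its part of degree $d-1$.

We call $\lambda$ *good for $L$* if
$$\dim\{\pi\mid\kappa(\pi,\lambda)\le i\}\le i/5\qquad\text{for all }i\ge0.$$
This does not depend on the choices made. Let $\mathcal G$ be the set of forms that are good for some $L$ of dimension $1$ or $2$. The next lemma also holds in characteristic $>d$.

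**Lemma 4.2.** a) *For all $j\ge0$, the cone $\{p\in V\mid\kappa(\partial_pf)\le j\}$ has dimension at most $j$.*

b) *The forms that are not good for $L$ make up a closed subset of codimension at least $\ell+2$ in $I_L$.*

c) *A form is good for at most one $L$.*

For a) we use Birch's diagonal argument [Bi]. The cone $\{(p,z)\mid d(\partial_pf)(z)=0\}\subset V^2$ meets the diagonal only at $0$, by Euler's formula and the smoothness of $X$. So it has dimension at most $N$. Its fibre over $p$ has dimension $N-\kappa(\partial_pf)$, and a) follows.

Goodness depends only on $g=(g_i)$. The bad $g$ form a closed set, by semicontinuity of the dimension of cones, and this set is stable under $GL(Y)$. Let $y_1,y_2,\dots$ be a basis of $Y$, and take $g_i=y_{5i-4}^{d-1}+\dots+y_{5i}^{d-1}$. Then $\kappa(\pi,\lambda)=5\sum\kappa(\partial_{p_i}f)$, so this $g$ is good by a). By lemma 2.3.a, the bad set has codimension at least $b_{\ell-11}\ge\binom{\ell-10}2\ge\ell+2$. This proves b).

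For c), let $\lambda$ be good for $L$, and suppose that $\lambda\in I_{L'}$ with $\dim L'\le2$. It is enough to show that $L\subset L'$. If not, choose $e\in L'^\perp$ which is nonzero on $L$. The derivative $\partial_e\lambda$ vanishes on $L'^\perp$, and its restriction to $L^\perp$ is $g_e=\sum x_i(e)g_i$. So $g_e$ lies in an ideal generated by two linear forms.

For every $p\in V$, the form $(\partial_pf)_{g_e}$ then vanishes on a linear space of codimension at most $2N$. It is a sum of at most $2N$ products, so its $\kappa$ is at most $4N$. The $\pi=(x_i(e)p)_i$ thus form an $N$-dimensional family with $\kappa(\pi,\lambda)\le4N$. This contradicts goodness. ∎

Before reducing to a finite field, we record two facts that use characteristic zero.

**(4.3)** Let $\mathcal E_i$ be the set of nonzero $\lambda\notin\mathcal G$ with $\kappa(f_\lambda)=i$. Then
$$\dim\mathcal E_i-\tfrac i2\le\max\big(b_\ell-n,\ 3c_\ell-\tfrac N2\big).$$
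Indeed, let $\Sigma$ be a component of the closure of $\mathcal E_i$. It is stable, and $i\ge\tau N$ by (1.1), where $\tau=\tau(\Sigma)\ge1$. If $\tau=1$, theorem 3.1 gives $\dim\Sigma\le3c_\ell$.

Let $\tau\ge2$. We have $\dim\Sigma\le\frac12\tau(b_\ell+1)$ even in the exceptional cases of theorem 3.1, since lemma 4.2.b and (3.8) give $\dim(\mathcal S_u\smallsetminus\mathcal G)\le\sigma_u-\ell-2\le u(b_\ell+1)$. Hence $\dim\Sigma-\frac i2\le\frac\tau2(b_\ell-n)\le b_\ell-n$.

**(4.4)** The vectors $p\ne0$ such that $\partial_pf$ vanishes on a hyperplane $H\ni p$ form a set of dimension at most $1$. Indeed, $X\cap\mathbf PH$ is then a cone with vertex $[p]$, so the differential of the Gauss map of $X$ is zero at $[p]$. The Gauss map is finite, so there are only finitely many such points. They are the star points of [CC].

We now reduce to a finite field as in (1.2), preserving (4.3) and (4.4). Put
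$$P_\ell=q^{a_\ell-\ell N}\,\#\{\varphi\in\operatorname{Hom}(W,V)\mid f\circ\varphi=0\},$$
and define $P_\ell^\circ$ in the same way, counting only injective $\varphi$. For $u=1,2$, let $M_{\ell,u}$ be the number of $u$-dimensional subspaces of $\mathbf F_q^\ell$, multiplied by $q^{a_\ell-a_{\ell-u}-uN}$. By (3.8),
$$M_{\ell,u}=O\big(q^{u(b_\ell-n)+\ell+2-4u}\big).\tag{4.5}$$

**Proposition 4.6.** *We have $P_\ell=1+M_{\ell,1}+M_{\ell,2}+O\big(q^{b_\ell-n}+q^{3c_\ell-N/2}\big)$.*

By orthogonality, $P_\ell=\sum_\lambda S(\lambda)$, where $S(\lambda)$ is the average of $\psi(f_\lambda)$. The term $\lambda=0$ equals $1$. By lemma 2.2 and (4.3), the other $\lambda\notin\mathcal G$ contribute only to the error term. By lemma 4.2.c, each rational point of $\mathcal G$ is good for a unique $L$, which is then rational.

Fix $L$; all subspaces of a given dimension give the same sum. Put $A=\dim I_L=a_\ell-a_{\ell-u}$ and $\theta=\ell+2-4u$. For $\lambda\in I_L$, write
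$$S(\lambda)=q^{-uN}\sum_\pi S_\pi(\lambda),$$
where $S_\pi(\lambda)$ is the average over the $\varphi$ with $\varphi|_L=\pi$. In view of (4.5), it is enough to prove that
$$\sum_{\lambda\text{ good for }L}\ \sum_\pi S_\pi(\lambda)=q^A+O(q^{A-\theta}).$$
We split the sum according to $j(\pi)=\max_i\kappa(\partial_{p_i}f)$. By lemma 4.2.a, the set where $j(\pi)\le j$ has dimension at most $uj$.

*The case $j(\pi)=0$.* Here $\pi=0$ and $S_0(\lambda)=1$. By lemma 4.2.b, the contribution is $q^A+O(q^{A-\ell-2})$.

*The case $j(\pi)\in\{1,2\}$.* We may extend the sum to all $\lambda\in I_L$, at the cost of an error $O(q^{2u+A-\ell-2})=O(q^{A-\theta})$. By orthogonality,
$$\sum_{\lambda\in I_L}S_\pi(\lambda)=q^{A-(\ell-u)N}\,\#Z_\pi,$$
where $Z_\pi\subset V^{\ell-u}$ is the set of $\varphi|_Y$ such that all the $\partial_{p_i}f$ vanish on $\varphi(W)$. One of these forms is nonzero, so $Z_\pi$ has codimension at least $\ell-u$. For $u=2$, the total is $O(q^{4+A-(\ell-2)})=O(q^{A-\theta})$.

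Let $u=1$. The $p_1$ with $\operatorname{codim}Z_\pi\ge\ell$ contribute $O(q^{2+A-\ell})=O(q^{A-\theta})$. For any other $p_1$, the set $Z_\pi$ contains a product $H_1\times\dots\times H_{\ell-1}$ of irreducible components of $\{\partial_{p_1}f=0\}$. The irreducible set $kp_1+H_1+H_2$ lies in this hypersurface and contains $H_1$ and $H_2$, so it equals both. Hence $H_1$ is a hyperplane containing $p_1$. By (4.4), these $p_1$ contribute $O(q^{1+A-(\ell-1)})=O(q^{A-\theta})$.

*The case $j(\pi)\ge3$.* Consider the set of pairs $(\pi,\lambda)$ with $\lambda$ good, $j(\pi)=j$ and $\kappa(\pi,\lambda)=i$. Suppose it is nonempty, of dimension $A+\Delta$. By lemma 2.2, it is enough to show that $\frac i2-\Delta\ge\theta$. Goodness gives $\Delta\le i/5$, which settles the case $i\ge10\ell/3$. Assume $i<10\ell/3$.

We first check that $j\le i$. Goodness, applied with $i=0$, shows that $g_1,\dots,g_u$ are linearly independent. As $u\le2$, they define a dominant map $Y^*\to k^u$. Restricting them to the line through $e\in Y^*$ gives $\kappa(\partial_pf)\le i$ for $p=\sum_\alpha g_\alpha(e)p_\alpha$. This condition on $p$ is closed, so it holds for each $p_\alpha$.

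Put $t=\lfloor i/j\rfloor$, and fix $\pi$ with, say, $\kappa(\partial_{p_1}f)=j$. The $g$ with $\kappa(\pi,\lambda)\le i$ form a stable set. If $t<\ell-u$, then by (1.1) this set misses the element with $g_1=y_1^{d-1}+\dots+y_{t+1}^{d-1}$ and no other component. By lemma 2.3.a, it has codimension at least $b_{\ell-u-t}$ in all cases. Thus $\Delta\le uj-b_{\ell-u-t}$, and
$$\tfrac i2-\Delta\ge j\big(\tfrac t2-u\big)+b_{\ell-u-t}.$$
If $t\ge4$, the right side is at least $3(\frac t2-u)+\ell-u-t\ge\theta$. If $t\le3$, it is at least $b_{\ell-5}-2j\ge\binom{\ell-4}2-7\ell\ge\theta$, since $\ell\ge64$. ∎

*Proof of theorem 4.1.* We have
$$b_r-n\le-(r+1),\qquad b_{r-1}-n\le-(2r+1).$$
Also $3c_\ell-N/2\le-(r+1)$, because $b\ge23\,c_{r+1}$. By (4.5), $M_{r,1}=O(1)$, and all the other $M_{\ell,u}$ with $\ell\le r$ are $O(q^{-r-1})$. Proposition 4.6 therefore gives
$$P_{r-2}=1+O(q^{-r-1}),\qquad P_{r-1}=1+O(q^{-r-1}),\qquad P_r=1+M_{r,1}+O(q^{-r-1}).$$

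A noninjective map kills a rational line, so $P^\circ_\ell\ge P_\ell-M_{\ell,1}P_{\ell-1}$. Hence $P_r^\circ$ and $P_{r-1}^\circ$ are both at least $1-O(q^{-r-1})$.

Now take $\ell=r+1$, and remove the maps whose kernel has dimension $1$ or $2$. Since $M_{r+1,u}=O(q^{r-1})$, proposition 4.6 gives
$$P_{r+1}^\circ\le P_{r+1}-M_{r+1,1}P_r^\circ-M_{r+1,2}P_{r-1}^\circ\le1+O(q^{b-n}+q^{-2}).$$
The number of rational points of $F_r(X)$ is $P_{r+1}^\circ\,q^\delta(1+O(q^{-1}))$. Parts a) and b) follow by (1.2).

For c), let $p=(1:\zeta:0:\dots:0)$ with $\zeta^d=-1$. The Fermat hypersurface contains the cone with vertex $p$ over the Fermat hypersurface $X'\subset\mathbf P^{n-2}$. The expected dimension of $F_{r-1}(X')$ is
$$r(n-1-r)-\binom{d+r-1}{r-1}=\delta+b-n.$$
If $n\le b$ and $\delta\ge0$, then by (1.2) the $r$-planes of $X$ through $p$ form a nonempty family of dimension at least $\delta+b-n$. This settles the case $n<b$.

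If $n=b$, this family contains a component of $F_r(X)$, by a). It is not all of $F_r(X)$: since $\delta\ge r+1$, a hyperplane section of $X$ avoiding $p$ contains an $r$-plane. ∎

**Corollary 4.7.** *Under the hypotheses of theorem 4.1.a, $F_r(X)$ is a local complete intersection, and its degree is given by the formula of* [DM], *th. 4.3. If $n\ge b+r$, it is integral.*

The scheme $F_r(X)$ is the zero locus of a section of a vector bundle, and has the expected codimension. This gives the first two assertions. For $n\ge b+r$, it has a nonempty smooth open subset ([St], §2). Being irreducible and Cohen–Macaulay, it is then reduced. ∎

**Remarks 4.8.** 1) For $r\ge22d$ and $n\ge b+r-1$, proposition 4.6 gives $P_{r+1}=O(1)$. The coefficients of $f\circ\varphi$ then form a regular sequence, so the map $\varphi\mapsto f\circ\varphi$ from $\operatorname{Hom}(k^{r+1},V)$ to the space of forms in $r+1$ variables is flat. Starr proved that it is dominant under the same bound on $n$, for all $r$ ([St], th. 1.1).

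2) The constant $22$ has not been optimized, and it is natural to expect that theorem 4.1.a holds for all $r\ge1$. The present argument cannot reach $r<d$. The forms $\lambda=x^2g$ have $\kappa(f_\lambda)=N$, and for $r<d$ they fill a variety of dimension greater than $b/2$, so lemma 2.2 no longer controls their contribution.
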